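# Random quantizers are optimal to all orders in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every arrangement of equal balls of density $\lambda$ in $\mathbb R^n$ leaves uncovered a proportion at least $e^{-\lambda}-O(n^{-A})$ of space, for every $A$. Independent random centres leave $e^{-\lambda}$, so this settles the high-dimensional partial covering problem of Erdős, Few and Rogers. It follows that the optimal quantization constant equals Zador's random-coding bound to all orders in $1/n$, and that lattices are optimal among all quantizers to the same precision. It also follows that the lower bound conjectured by Conway and Sloane in 1985 holds in all sufficiently large dimensions.

## 1. Introduction

For $p\ge1$, the quantization constant is
$$Q_{n,p}=\lim_{N\to\infty}N^{p/n}\min_{|X|\le N}\int_{[0,1]^n}\operatorname{dist}(x,X)^p\,dx .$$
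It governs approximation by finitely supported measures. For a compactly supported density $\rho$ on an $n$-dimensional Riemannian manifold, the least $W_p$-distance to an $N$-point measure is asymptotic to $(Q_{n,p}\|\rho\|_{n/(n+p)})^{1/p}N^{-1/n}$ [Z, GL, Kl]. In Kloeckner's notation, $Q_{n,p}=\theta(n,p)^p$. We write $G_n=Q_{n,2}/n$. We denote by $V_n$ the volume of the unit ball and by $\gamma$ Euler's constant.

### Previous results

The constant $Q_{n,p}$ is known only for $n=1$ and, by Fejes Tóth [F], for $n=2$. In high dimension the best asymptotic estimates we know of are Zador's [Z]:
$$\frac{n}{n+p}\,V_n^{-p/n}\ \le\ Q_{n,p}\ \le\ Z_{n,p}:=\Gamma\Big(1+\frac pn\Big)V_n^{-p/n}. \tag{1.1}$$
The lower bound treats each cell as a ball, and the upper bound uses independent random points. For fixed $p$ their ratio is $1+(1-\gamma)p/n+O(n^{-2})$.

Gersho [G] conjectured that $Q_{n,p}$ is attained by a tiling with congruent cells. Conway and Sloane [CS] conjectured that $G_n\ge G_n^{\rm CS}$, where $G_n^{\rm CS}$ is the value for a hypothetical tiling by regular simplices (see §7). Both conjectures hold for $n\le2$.

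For $p=2$, Ordentlich [O] showed that lattices attain $Z_{n,2}$ up to an exponentially small relative error. He also reports Agrell's numerical observation that Zador's upper bound is very close to $G_n^{\rm CS}$. Liu [L] improved the ball bound for lattice quantizers.

The underlying geometric problem was studied by Erdős, Few and Rogers [EFR]: what proportion of space can equal balls of total density $1$ cover? Random centres cover $1-1/e\approx0.632$. For large $n$, [EFR] gives the upper bound of approximately $0.92334$.

Hoehner and Kur [HK1] conjectured that random centres are asymptotically optimal. They proved this for antipodal families of $N\to\infty$ spherical caps with $\log N=o(\sqrt n)$ [HK2], a range that excludes the Euclidean limit. The regular simplex is now known to be optimal for $n+2$ caps on $S^n$ [JLTW]; see [Mu] for the Gaussian analogue.

### New results

A set $X\subset\mathbb R^n$ is *periodic* if it is a finite union of cosets of a full-rank lattice. Let $\varrho$ be its number of points per unit volume. Let $u(X,r)$ be the proportion of space at distance more than $r$ from $X$.

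**Theorem 1.** *For every $A>0$ there is $C_A$ such that, for all $n$, all periodic $X\subset\mathbb R^n$ and all $r>0$,*
$$u(X,r)\ \ge\ e^{-\lambda}-C_An^{-A},\qquad \lambda=\varrho V_nr^n .$$

The main term is sharp, because $N$ independent points on a large torus leave $(1-\lambda/N)^N$ uncovered on average. The theorem extends to arbitrary $X$ of upper density at most $\varrho$, with densities measured along large cubes: restrict $X$ to a large cube and repeat it periodically. In particular, the optimal proportion in the Erdős–Few–Rogers problem tends to $1-1/e$.

Let $Q_p(X)$ be $\varrho^{p/n}$ times the mean of $\operatorname{dist}(\cdot,X)^p$, and let $Q^{\rm lat}_{n,p}$ be its infimum over lattices.

**Theorem 2.** *Let $A>0$ and $n\to\infty$.*

*(a) Uniformly for $1\le p\le An$,*
$$Q_{n,p}=\Gamma\Big(1+\frac pn\Big)V_n^{-p/n}\,\big(1-O(n^{-A})\big).$$

*(b) For fixed $p$, we have $Q_{n,p}\le Q_{n,p}^{\rm lat}\le(1+O(n^{-A}))\,Q_{n,p}$.*

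*(c) Fix $p$, and suppose that periodic sets $X_n\subset\mathbb R^n$ of density $1$ satisfy $Q_p(X_n)\le(1+o(1/n))Q_{n,p}$. Then, for a uniform point $x$, the variable $V_n\operatorname{dist}(x,X_n)^n$ converges in law to a standard exponential.*

Part (a) determines the complete asymptotic expansion of the quantization constant. For example,
$$2\pi e\,G_n=1+\frac{\log(\pi n)-2\gamma}{n}+O\Big(\frac{\log^2n}{n^2}\Big).$$
Part (b) says that the value predicted by Gersho's conjecture is correct to all orders in $1/n$.

**Corollary 3.** *The Conway–Sloane conjecture holds for all sufficiently large $n$. More precisely,*
$$\frac{G_n}{G_n^{\rm CS}}=1+\frac{2\log^2n}{n^2}+O\Big(\frac{\log n}{n^2}\Big).$$

We do not compute the dimension threshold. The Conway–Sloane conjecture in small dimensions, and Gersho's conjecture in any fixed dimension $n\ge3$, are not settled here.

### Idea of the proof

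We run the heat flow on each ball separately, in the spirit of Gaussian interpolation [S]. After time $\log^2n$ each ball is diffuse, and Jensen's inequality bounds the smoothed uncovered volume from below by $e^{-\lambda}$, with a nonnegative gap.

The change along the flow is a sum over pairs of centres, weighted essentially by the cosine of the angle they subtend. Acute pairs have the favourable sign, and obtuse pairs almost never occur (§3). Nearly orthogonal pairs contribute an approximately polynomial function of time, which is therefore controlled by its values at late times (§4). At late times this function is much smaller than the Jensen gap (§5), so the gap absorbs it.

## 2. The smoothed ball

Fix an even integer $k\ge4$, take $n$ large in terms of $k$, and set
$$K=\log^2n,\qquad t_0=n^{-k},\qquad \eta=n^{-1/20},\qquad T=\eta^{-2}.$$
Constants $c,C>0$ depend only on $k$. The letter $M$ denotes a quantity of the form $CK^C$. All of these may change from line to line. A quantity is *negligible*, written $O(n^{-\infty})$, if it is $O(n^{-A})$ for every $A$, uniformly in $X$ and in all time parameters.

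We shall prove
$$u\ge e^{-\lambda}-M\eta^{k/2}, \tag{2.1}$$
which implies Theorem 1 because $k$ is arbitrary. We may assume $\lambda\le K$. By scaling we take $r=\sqrt n$.

Write $X=\{c_i\}$ and $B=\{|y|^2\le n\}$. Let $m$ be the uniform probability measure on the period torus, and let $\langle\cdot\rangle$ denote the average with respect to $m$.

The *level* of $y\in\mathbb R^n$ is $z(y)=(|y|^2-n)/2$. Put $y_i=x-c_i$ and $z_i=z(y_i)$. With $w(z)=(1+2z/n)^{n/2-1}$ for $z>-n/2$, we have
$$\Big\langle\sum_i\psi(z_i)\Big\rangle=\lambda\int\psi\, w\,dz,\qquad \big\langle\#\{i:z_i\le a\}\big\rangle\le\lambda e^a. \tag{2.2}$$

Let $g$ be a standard Gaussian vector, put $\sigma=\sqrt{2t/n}$, and define
$$f_t(y)=\mathbb P(y+\sigma g\in B),\qquad\text{so that}\qquad \partial_tf_t=\tfrac1n\Delta f_t .$$
This function is radial and radially decreasing. We also regard it as a function of the level, and $f_t',f_t^{(l)}$ denote derivatives in the level.

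The function $f_t/|B|$ is the density of $Y_t=\xi+\sigma g$, where $\xi$ is uniform in $B$ and independent of $g$. Thus $z(Y_t)$ has density $f_tw$, and
$$z(Y_t)=z(\xi)+\sigma\,\xi\cdot g+t|g|^2/n .$$
Here $z(\xi)\le0$ and $\mathbb P(z(\xi)<-a)\le e^{-a}$. The middle term is conditionally Gaussian with variance at most $2t$. Hence
$$\mathbb P\big(|z(Y_t)-t|>t/4\big)\le Ce^{-cK}\qquad(K\le t\le n). \tag{2.3}$$
For $a=\sqrt n(|y|-\sqrt n)\ge0$, comparison with a half-space gives
$$f_t(y)\le e^{-a^2/4t}. \tag{2.4}$$
Since $z=a+a^2/2n$, we have $a\ge z/2$ when $0\le z\le n$.

For a given $t$, write $f=f_t$, $v=f(1-f)$ and $\ell=\log(1/v)>1$. Call $y$ *regular* if $|z(y)|\le K^2$ and $\ell(y)\le K^3$.

**Lemma 4.** *Let $t_0\le t\le5K$ and $1\le l\le 2k+2$.*

*(a) Every Cartesian partial derivative of $f$ of order $l$ is bounded in absolute value by $C\sigma^{-l}v\ell^C$.*

*(b) For each fixed $C$, the quantity $\varrho\int_{\rm irregular}v\ell^C\,dy$ is negligible.*

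*(c) At regular points, $|f^{(l)}|\le Mt^{-l/2}v$ and $|f^{(l)}|\le Mt^{-(l-1)/2}|f'|$.*

*(d) If $t\ge K$ and $K\le z\le n$, then $|f^{(l)}|\le Mf+e^{-K^2}$ and $f^{(k)}\ge f/M-e^{-K^2}$.*

*(e) We have $\varrho\int|f_{t_0}-1_B|\le C\lambda\sqrt{t_0}$. If $t\ge K$, then $\varrho\int f_t^2$ is negligible.*

*Proof.* (a) The derivative equals $\sigma^{-l}\mathbb E[H(g)1_B(y+\sigma g)]$, where $H$ is a Hermite polynomial with mean zero and $\|H\|_q\le Cq^{l/2}$. We may replace $1_B$ by $1_B-1$. Apply Hölder's inequality with $q=1+\ell$, and use $\min(f,1-f)^{1-1/q}\le2ev$.

(b) By (2.2), the region $z<-K^2$ contributes at most $C\lambda e^{-K^2}$. The region where $|z|\le K^2$ and $\ell>K^3$ contributes at most $C\lambda e^{K^2-K^3/2}$. On $z>K^2$ use $v\ell^C\le C\sqrt f$ and (2.4). This region contributes at most $C\lambda\int_{K^2/2}^\infty e^{a-a^2/40K}da$.

(c) Put $R=|y|$. Since $\partial_z=R^{-1}\partial_R$, there are constants $c_{lq}$, with $c_{ll}=1$, such that
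$$f^{(l)}=\sum_{q=1}^lc_{lq}\,R^{-2(l-q)}(R\sigma)^{-q}\,\sigma^q\partial_R^qf. \tag{2.5}$$
In both (c) and (d), $R^2\asymp n$ and $(R\sigma)^2\asymp t$. So the first bound follows from (a).

For the second bound, let $\Phi$ and $\varphi$ be the normal distribution function and density. Conditioning on the component $g^\perp$ of $g$ orthogonal to $y$ gives
$$f=\mathbb E[\Phi(b_+)-\Phi(b_-)],\qquad b_\pm=\frac{\pm(n-\sigma^2|g^\perp|^2)_+^{1/2}-R}{\sigma},\qquad b_-\le-\sqrt n. \tag{2.6}$$
Splitting at $|b|=K^2$ shows that $|\varphi^{(q-1)}(b)|\le M\varphi(b)+Ce^{-K^4/4}$. Therefore
$$\sigma^q|\partial_R^qf|\le M\sigma|\partial_Rf|+Me^{-K^4/4}.$$
The function $f$ is log-concave on $\mathbb R^n$, and it is at least $1-e^{-n}$ at the origin. At a regular point this gives $-\partial_R\log f\ge v/2R$, and so $|\partial_Rf|\ge e^{-2K^3}/2R$. The additive error can thus be absorbed into the first term, and (2.5) gives the claim.

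(d) By (a), $\sigma^q|\partial_R^qf|\le Mf+e^{-2K^2}$; distinguish the cases $\ell\le K^3$ and $\ell>K^3$. This gives the first bound. In (2.6) we now have $b_+\le-c\sqrt K$, so $\varphi^{(k-1)}(b_+)\ge\Phi(b_+)$. Since $k$ is even, $\sigma^k\partial_R^kf\ge f-Ce^{-n/4}$. The terms of (2.5) with $q<k$ carry a factor $O(1/n)$, and the second bound follows.

(e) The first quantity equals $2\lambda\,\mathbb P(z(Y_{t_0})>0)$. The density of $z(\xi)$ is at most $1$. Conditionally on $\xi$, the increment $z(Y_t)-z(\xi)$ is stochastically dominated by $\sqrt{2t}|g_1|+t|g|^2/n$. This proves the first bound. The second quantity equals $\lambda\,\mathbb Ef_t(Y_t)$, which is negligible by (2.3) and (2.4). ∎

Write $f_i=f_t(y_i)$, and similarly $f_i',v_i,\ell_i$. Define
$$W_t=\sum_if_i,\qquad F_t=\prod_i(1-f_i),\qquad U(t)=\langle F_t\rangle .$$
Then $\langle W_t\rangle=\lambda$. Since $1-f^2\le(1-f)e^f\le1$,
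$$e^{-W_t}\Big(1-\sum_if_i^2\Big)\le F_t\le e^{-W_t}. \tag{2.7}$$
Put $\delta_t=W_t-\lambda$, and define the *Jensen gap*
$$J=\langle e^{-\delta_K}-1+\delta_K\rangle\ge0.$$
Lemma 4(e), (2.7) and Jensen's inequality give
$$u\ge U(t_0)-M\sqrt{t_0},\qquad U(K)\ge e^{-\lambda}(1+J)-O(n^{-\infty}),\qquad U(5K)\ge e^{-\lambda}-O(n^{-\infty}). \tag{2.8}$$

## 3. Three kinds of pairs

Define
$$\kappa_{ij}=1-\frac{|c_i-c_j|^2}{2n},\qquad \rho_{ij}=\frac{y_i\cdot y_j}{n}=\kappa_{ij}+\frac{z_i+z_j}{n}. \tag{3.1}$$
A pair $\{i,j\}$ is called

- *near* if $\kappa_{ij}>\eta$,
- *generic* if $-\eta^4\le\kappa_{ij}\le\eta$,
- *far* if $\kappa_{ij}<-\eta^4$.

This classification does not depend on $x$.

**Lemma 5.** *Let $\mathcal B$ be the set of $x$ for which some far pair has $z_i,z_j\le n^{1/4}$. Then $m(\mathcal B)$ is negligible.*

*Proof.* Put $D=n^{1/4}$ and $\beta=1-2n^{-1/2}$. Let $x'$ be uniform on the torus, and put $x=x'+n^{-1/4}g$, which is also uniform. Let $\Theta=\sum_ie^{-\beta z_i(x')}$. By Stirling's formula,
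$$\mathbb E\Theta=\varrho\, e^{\beta n/2}(2\pi/\beta)^{n/2}\le C\lambda\sqrt n .$$
Thus, outside an event of negligible probability, $\Theta\le e^D$ and $|g|^2/\sqrt n\ge\sqrt n-D$.

For a pair $\{i,j\}$ put $s=z_i(x')+z_j(x')$ and $b=2x'-c_i-c_j$. Then
$$|b|^2=2n(1+\kappa_{ij})+4s,\qquad z_i(x)+z_j(x)=s+n^{-1/4}g\cdot b+|g|^2/\sqrt n .$$
Condition on $x'$. By the exponential Markov inequality, the probability that both $z_i(x)+z_j(x)\le2D$ and $|g|^2/\sqrt n\ge\sqrt n-D$ is at most
$$\exp\Big(3D-\sqrt n-s+\frac{|b|^2}{2\sqrt n}\Big)=\exp\big(3D+\sqrt n\,\kappa_{ij}-\beta s\big).$$
When $\Theta\le e^D$, the sum of this over all far pairs is at most $\exp(5D-n^{3/10})$. ∎

## 4. Differentiating along the flow

Regard $F_t$ as a function of independent variables $y_i\in\mathbb R^n$. For a pair $e=\{i,j\}$, let $L_e=\frac2n\nabla_i\cdot\nabla_j$. Let $\mathcal A$ be the sum of the $L_e$ over generic pairs, and $\mathcal A'$ the sum over all other pairs.

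After differentiating, we substitute $y_i=x-c_i$. Since $X$ is periodic and $f_t$ has Gaussian decay, all resulting series converge with all their derivatives, locally uniformly in $t>0$. They define periodic functions of $x$. Put
$$D_q(t)=\langle\mathcal A^qF_t\rangle,\qquad E_q(t)=\langle\mathcal A'\mathcal A^qF_t\rangle,\qquad\text{so that } D_0=U .$$

The operators commute, and $\partial_tF_t=\frac1n\sum_i\Delta_iF_t$. Hence $\frac1n\Delta_x$ acts on $\mathcal A^qF_t$ as $\partial_t+\mathcal A+\mathcal A'$. A Laplacian has mean zero on the torus, so
$$D_q'=-D_{q+1}-E_q. \tag{4.1}$$

Call an index $i$ regular if $y_i$ is regular. Write $F_{ij}=\prod_{l\ne i,j}(1-f_l)$, so that $L_{\{i,j\}}F_t=2\rho_{ij}f_i'f_j'F_{ij}$. For regular indices, (3.1) gives $|\rho_{ij}|\le2\eta$ on generic pairs and $\rho_{ij}\ge\eta/2$ on near pairs. In particular,
$$N(t):=\Big\langle\sum_{e\text{ near, both indices regular}}L_eF_t\Big\rangle\ \ge0 .$$

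**Lemma 6.** *For $t_0\le t\le5K$ we have $E_0=N+O(n^{-\infty})$, and*
$$|D_{k+1}|\le M(\eta/t)^{k+1},\qquad |E_q|\le M(\eta/t)^qN+O(n^{-\infty})\quad(1\le q\le k).$$

*Proof.* Consider a term $L_{e_1}\cdots L_{e_d}F_t$ with $d\le k+1$. View the pairs as the edges of a multigraph with vertex set $V=\bigcup e_l$. Each $V$ arises from at most $C$ terms. Put
$$\pi_V=\prod_{i\in V}v_i\prod_{i\notin V}(1-f_i).$$
By comparison with independent events of probabilities $f_i$, we have $\sum_V\pi_V\le1$ and $\sum_{V\ni i}\pi_V\le v_i$.

*Negligible terms.* By Lemma 4(a), the term is at most $n^C\pi_V\prod_{i\in V}\ell_i^C$ in absolute value. If $V$ contains an irregular index, choose one with the largest $\ell_i$. The sum of all such terms is then at most $n^C\sum_{i\text{ irregular}}v_i\ell_i^C$, whose mean is negligible by Lemma 4(b).

Terms with all indices regular and with a far edge occur only on $\mathcal B$, and their sum is at most $n^C$. Their mean is negligible by Lemma 5.

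*The remaining terms.* We have $\nabla z=y$ and $\nabla^2z=\mathrm{Id}$. So the tensor $\nabla^lf$ is a sum over the partial matchings of its $l$ slots. A matching with $b$ pairs contributes $f^{(l-b)}$, a Kronecker delta for each pair, and a factor $y$ for each unmatched slot.

Contracting along the edges expresses our term as a sum of at most $C$ products of the form
$$(\text{coefficient})\cdot\prod_{i\in V}f^{(l_i)}(z_i)\prod_{i\notin V}(1-f_i),\qquad l_i\ge1,\quad\sum l_i\le2d.$$
In each product the matchings join the edges into paths and cycles. Up to the factor $\pm2^d$, the coefficient is a product over these. A path consisting of one edge $e$ contributes $\rho_e$. A path or cycle with $b\ge2$ edges contributes $O(n^{1-b})=O(\eta^b)$.

If all edges are generic, the coefficient is $O(\eta^d)$. By Lemma 4(c), the term is then at most $M(\eta/t)^d\pi_V$. Summing over $V$ bounds $D_{k+1}$.

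Now suppose there is one near edge $e=\{i,j\}$ and there are $q$ generic edges. The coefficient is $O(\eta^q\rho_e)$. Use the second bound of Lemma 4(c) at $i$ and $j$, and the first bound elsewhere. The term is at most
$$M(\eta/t)^q\,(L_eF_t)\prod_{l\in V\setminus e}f_l .$$
Summing over the generic edges replaces the last product by at most $C(1+W_t)^{2q}$. This is at most $M$ where $W_t\le K$. Where $W_t>K$, the sum of all these terms is at most $n^C(1+W_t)^Ce^{-W_t}$, which is negligible. This bounds $E_q$. For $q=0$, the remaining terms are exactly those defining $N$. ∎

Put
$$\mathcal D=\int_{t_0}^{5K}|D_1|\,dt,\qquad \mathcal N=\int_{t_0}^{5K}N\,dt.$$

**Proposition 7.** $\displaystyle\ \mathcal D\le C\int_{4K}^{5K}|D_1|\,dt+M\eta\,\mathcal N+M\eta^k.$

*Proof.* Define the polynomial $P(t)=\sum_{q=1}^k\frac{(5K-t)^{q-1}}{(q-1)!}D_q(5K)$. Differentiate $\sum_{q=1}^k\frac{(s-t)^{q-1}}{(q-1)!}D_q(s)$ in $s$, and use (4.1). This gives
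$$D_1(t)-P(t)=\int_t^{5K}\Big[\frac{(s-t)^{k-1}}{(k-1)!}D_{k+1}(s)+\sum_{q=1}^k\frac{(s-t)^{q-1}}{(q-1)!}E_q(s)\Big]ds .$$
Integrating in $t$ and applying Lemma 6, we obtain
$$\int_{t_0}^{5K}|D_1-P|\le\int_{t_0}^{5K}\Big(s^k|D_{k+1}|+\sum_{q=1}^ks^q|E_q|\Big)ds\le M\eta^k+M\eta\,\mathcal N .$$
Here we used $\int_{t_0}^{5K}ds/s\le M$. Finally, $\int_0^{5K}|P|\le C\int_{4K}^{5K}|P|$, by scaling and the equivalence of norms on polynomials of degree less than $k$. The triangle inequality finishes the proof. ∎

## 5. The Jensen gap controls the generic pairs

**Proposition 8.** *For $4K\le t\le5K$, we have $|D_1(t)|\le M\eta^{1/2}e^{-\lambda}J+M\eta^{k/2}$.*

Fix such a $t$. Write $f=f_t$, $W=W_t$, $\delta=\delta_t$, and put
$$J_*=J+\eta^k,\qquad \varepsilon=\exp(-K^{3/4}).$$
Both $\varepsilon$ and $e^{-cK}/\varepsilon$ are negligible. We shall follow $W$ along a random ray issuing from a centre.

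### Step 1. Good points

For $s\ge K$, the function $\delta_s$ is an average of translates of $\delta_K$. By convexity, and because $e^{-a}-1+a\ge c\min(a^2,|a|)$,
$$\langle e^{-\delta_s}-1+\delta_s\rangle\le J,\qquad\langle\min(\delta_s^2,|\delta_s|)\rangle\le CJ. \tag{5.1}$$
We have $|a|\min(|b|,1)\le\min(a^2,|a|)+\min(b^2,|b|)$. Consequently, for $s\ge K$ and every measurable set $S$,
$$\langle|\delta_s|\min(|\delta|,1)\rangle\le CJ,\qquad\langle W_s1_S\rangle\le(\lambda+1)m(S)+CJ. \tag{5.2}$$

Call $x$ *good* if all of the following hold:

1. $x\notin\mathcal B$ and $|\delta(x)|\le1$.
2. All levels $z_i$ are at least $-K$, and at most $e^{8K}$ of them are at most $7K$.
3. $\sum_{i:\,z_i\notin[2K,7K]}f(z_i-1)\le\varepsilon$.

The first condition fails on a set of measure at most $CJ_*$, by Lemma 5 and (5.1). The second fails on a set of negligible measure, by (2.2). For the third, note that $w(z)\le3w(z-1)$ for $z\ge-K$. By (2.2) and (2.3), the part of the sum with $z_i\ge-K$ has mean at most $C\lambda e^{-cK}$, and Markov's inequality applies. Hence
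$$m(\text{not good})\le CJ_*. \tag{5.3}$$

### Step 2. Rays

Choose independently a centre $c_j$, uniformly modulo periods, a uniform direction $\theta\in S^{n-1}$, and a level $\zeta_*$ with the law of $z(Y_K)$. Call this triple a *ray*, and put
$$x(\zeta)=c_j+\sqrt{n+2\zeta}\;\theta .$$
For $t\le s\le t+(k+1)T$, let $\zeta_s$ be independent of the ray, with the law of $z(Y_s)$.

Let $\mathbf P$ and $\mathbf E$ denote $\lambda$ times probability and expectation. For every $\psi$ invariant under simultaneous translation of $c_j$ and $x$ by periods,
$$\mathbf E\,\psi(j,x(\zeta_s))=\Big\langle\sum_jf_s(x-c_j)\psi(j,x)\Big\rangle. \tag{5.4}$$
In particular, $x(\zeta_s)$ has density $W_s$ with respect to $m$. Likewise, $x(\zeta_*)$ has density $W_K$.

A ray is *good* if $x(\zeta_*)$ is good and $0\le\zeta_*<2K$. Let $\mathcal G_s$ be the event that the ray is good, $x(\zeta_s)$ is good, and $3K\le\zeta_s\le2kT$. By (2.3), (5.2) and (5.3),
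$$\mathbf P(\mathcal G_s^c)\le MJ_*. \tag{5.5}$$

The level of $x(\zeta)-c_i$ and its derivative are
$$z_i(\zeta)=\zeta+\sqrt{n+2\zeta}\;\theta\cdot(c_j-c_i)+\tfrac12|c_i-c_j|^2,\qquad z_i'(\zeta)=\frac{\rho_{ij}}{1+2\zeta/n}. \tag{5.6}$$

On a good ray, let $I=\{i:z_i(\zeta_*)\in[2K,7K]\}$. Then $j\notin I$ and $|I|\le e^{8K}$. No $i\in I$ is far from $j$, because $x(\zeta_*)\notin\mathcal B$. On other rays put $I=\emptyset$. Split $I=I_{\rm gen}\cup I_{\rm near}$ according to the type of $\{i,j\}$, and define
$$h(\zeta)=\sum_{i\in I_{\rm gen}}f(z_i(\zeta)),\qquad\nu(\zeta)=\sum_{i\in I_{\rm near}}f(z_i(\zeta)).$$

Consider a good ray and $0\le\zeta\le3kT$. If $i$ is not far from $j$, then $|c_i-c_j|^2\le3n$, so (5.6) gives $z_i^{(l)}=O(n^{1-l})$ for $l\ge2$. Evaluating $z_i'$ at $\zeta_*$ with (3.1), we obtain
$$z_i'\ge-2\eta^4\quad(i\text{ not far from }j),\qquad z_i'=\kappa_{ij}+O(T/n)\quad(i\in I). \tag{5.7}$$
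So for $\zeta\in\mathcal I:=[2K,3kT]$, every $i$ not far from $j$ satisfies $z_i(\zeta)\ge z_i(\zeta_*)-6k\eta^2$. For $i\in I$ we also have $K\le z_i(\zeta)\le n$, so Lemma 4(d) applies. We draw three conclusions.

First, Lemma 4(d) and Gronwall's inequality give $f(z-6k\eta^2)\le2f(z)+e^{-K^2}$ for $z\in[2K,7K]$. For $i\in I_{\rm gen}$ we have $z_i^{(l)}=O(\eta^l)$ for all $l\ge1$. By Lemma 4(d) and the chain rule, on $\mathcal I$,
$$h+\nu\le2\lambda+3,\qquad|h^{(l)}|\le M\eta^l\quad(1\le l\le2k). \tag{5.8}$$

Second, for $i\in I_{\rm near}$ we have $z_i'\ge\eta/2$, so $z_i(\zeta)\ge K^2$ once $\zeta\ge T/2$. By (2.4),
$$\nu(\zeta)=O(n^{-\infty})\qquad(T/2\le\zeta\le3kT). \tag{5.9}$$

Third,
$$0\le W(x(\zeta_s))-h(\zeta_s)-\nu(\zeta_s)\le2\varepsilon\qquad\text{on }\mathcal G_s. \tag{5.10}$$
Indeed, the indices outside $I$ that are not far from $j$, including $j$ itself, contribute at most $\varepsilon$, by condition 3 at $x(\zeta_*)$. The indices far from $j$ have level above $n^{1/4}$ at $x(\zeta_s)\notin\mathcal B$. They contribute at most $\varepsilon$, by condition 3 at that point.

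Fix a smooth cutoff $0\le\chi\le1$, supported in $\mathcal I$ and equal to $1$ on $[3K,2kT]$, with derivatives up to order $2k$ bounded by $C$. Let $\Psi:[0,\infty)\to\mathbb R$ have supremum norm and Lipschitz constant at most $M$. By (5.4) and (5.2),
$$\mathbf E\,\Psi(W(x(\zeta_s)))=\lambda\langle\Psi(W)\rangle+\langle\delta_s(\Psi(W)-\Psi(\lambda))\rangle=\lambda\langle\Psi(W)\rangle+O(MJ).$$
With (5.5) and (5.10), this yields
$$\mathbf E\big[(\chi\,\Psi(h+\nu))(\zeta_s)\big]=\lambda\langle\Psi(W)\rangle+O(MJ_*). \tag{5.11}$$
The main term does not depend on $s$.

We shall also differentiate in $s$. For smooth compactly supported $\psi$, the heat equation gives $\frac d{ds}\mathbb E\psi(\zeta_s)=\mathbb E\,\mathcal L\psi(\zeta_s)$, where
$$\mathcal L\psi=(1+2\zeta/n)\psi''+\psi'=w^{-1}\big((1+2\zeta/n)\,w\,\psi'\big)'. \tag{5.12}$$
Since $\partial^l\mathcal L=(1+2\zeta/n)\partial^{l+2}+(1+2l/n)\partial^{l+1}$, induction gives, on $\mathcal I$,
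$$\mathcal L^k=\sum_{l=k}^{2k}a_l(\zeta)\,\partial^l,\qquad1\le a_k\le2,\quad|a_l|\le C. \tag{5.13}$$

### Step 3. Near centres have small mass

Put $\bar h(s)=\mathbf E[(\chi h)(\zeta_s)]$ and $\bar\nu(s)=\mathbf E[(\chi\nu)(\zeta_s)]$. We claim that
$$\bar\nu(s)\le MJ_*\qquad(t\le s\le t+T). \tag{5.14}$$

Fix $i\in I_{\rm gen}$ and $\zeta\in\mathcal I$, and put $b=z_i'(\zeta)$, so that $|b|\le2\eta$. By the chain rule, for $k\le l\le2k$,
$$\partial^l[f(z_i)]=b^lf^{(l)}(z_i)+O\big(n^{-1}(|b|+n^{-1/2})^{l-2}\big)\big(Mf(z_i)+e^{-K^2}\big).$$
If $|b|\ge n^{-1/4}$, then (5.13) gives
$$\mathcal L^k[f(z_i)]=b^k\Big(a_kf^{(k)}(z_i)+O(\eta)\big(Mf(z_i)+e^{-K^2}\big)\Big)\ge-Ce^{-K^2}.$$
Here we used that $k$ is even, together with the lower bound in Lemma 4(d). If $|b|<n^{-1/4}$, then $|\mathcal L^k[f(z_i)]|\le Cn^{-k/4}(Mf(z_i)+e^{-K^2})$.

Summing over $i$ gives $\mathcal L^kh\ge-Mn^{-k/4}$ on $\mathcal I$. The terms involving derivatives of $\chi$ have negligible expectation, by (2.3) and (5.8). Hence
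$$\bar h^{(k)}(s)\ge-Mn^{-k/4}.$$

Apply the finite difference $\psi\mapsto\sum_{l=0}^k(-1)^l\binom kl\psi(s+lT)$ to the following three functions.

- On $\bar h+\bar\nu$ it is $O(MJ_*)$, by (5.11) with $\Psi(a)=\min(a,2\lambda+3)$.
- On $\bar h$ it is at least $-MT^kn^{-k/4}\ge-M\eta^k$.
- On $\bar\nu$ it equals $\bar\nu(s)+O(n^{-\infty})$, by (5.9) and (2.3).

This proves (5.14).

### Step 4. A derivative bound

From now on, let $\Psi$ be a fixed smooth compactly supported function of $a-\lambda$ such that $\Psi'(a)=e^{\lambda-a}$ for $|a-\lambda|\le1$. Put
$$\bar\Psi(s)=\mathbf E\big[(\chi\,\Psi(h))(\zeta_s)\big].$$
By (5.11) and (5.14), $\bar\Psi$ is within $MJ_*$ of a constant on $[t,t+T]$. By (5.8), (5.13) and (2.3), $|\bar\Psi^{(k)}|\le M\eta^k$ there.

On an interval of length $H$, Taylor's formula and the equivalence of norms on polynomials give the Landau–Kolmogorov inequality
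$$\|\psi'\|_\infty\le C\big(H^{-1}\|\psi\|_\infty+H^{k-1}\|\psi^{(k)}\|_\infty\big).$$
Apply it to $\bar\Psi$ minus that constant, with $H=\eta^{-1/2}$. We obtain
$$|\bar\Psi'(t)|\le M\eta^{1/2}J+M\eta^{k/2}. \tag{5.15}$$

### Step 5. Comparing $D_1(t)$ with $-e^{-\lambda}\bar\Psi'(t)$

At the point $x=x(\zeta_t)$, define
$$\Xi=1_{\{j\text{ regular}\}}\frac{f_j'}{f_j}\sum_{\substack{i\text{ regular}\\ \{i,j\}\text{ generic}}}\rho_{ij}f_i',\qquad
\widetilde\Xi=1_{\{j\text{ regular}\}}\frac{f_j'}{f_j}\sum_{i\in I_{\rm gen}}\rho_{ij}f_i' .$$
By Lemma 4(c), $|\Xi|\le M\eta W$. By (5.6), the sum in $\widetilde\Xi$ equals $(1+2\zeta_t/n)h'(\zeta_t)$. So $|\widetilde\Xi|\le M\eta$ whenever $\zeta_t\in\mathcal I$.

On $\mathcal G_t$ the difference $\Xi-\widetilde\Xi$ is negligible. Indeed, regular indices outside $I$ contribute at most $M\varepsilon$, by (5.10). Each of the at most $e^{8K}$ irregular indices in $I$ has $f_i\le e^{-cK^3}$, and hence $|f_i'|\le2e^{-K^2}$ by Lemma 4(d).

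By definition,
$$D_1(t)=\Big\langle\sum_j\ \sum_{i:\,\{i,j\}\text{ generic}}\rho_{ij}f_i'f_j'F_{ij}\Big\rangle .$$
The terms with an irregular index are negligible, as in Lemma 6. By (2.7) and $F_t\le F_{ij}\le e^{f_i+f_j-W}$, we have $|F_{ij}-e^{-W}|\le Ce^{-W}(\sum_lf_l^2)^{1/2}$. Replacing $F_{ij}$ by $e^{-W}$ in the regular terms therefore costs at most $M\langle\sum_lf_l^2\rangle^{1/2}$, which is negligible. By (5.4),
$$D_1(t)=\mathbf E[e^{-W}\Xi]+O(n^{-\infty}).$$

Where $|\delta|>1$, we have $W^2e^{-W}\le Me^{-\lambda}(e^{-\delta}-1+\delta)$. By (5.1), that region contributes at most $M\eta e^{-\lambda}J$. Where $|\delta|\le1$, the integrand equals $e^{-\lambda}\Psi'(W)\Xi$ and is bounded by $M\eta e^{-\lambda}$. So (5.5) gives
$$D_1(t)=e^{-\lambda}\,\mathbf E[1_{\mathcal G_t}\Psi'(W)\,\Xi]+O(M\eta e^{-\lambda}J_*)+O(n^{-\infty}). \tag{5.16}$$

On the other hand, $\zeta_t$ has density $fw$. Integration by parts using (5.12) gives
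$$-\bar\Psi'(t)=\mathbf E\Big[\frac{f'}{f}(\zeta_t)\,\Big(1+\frac{2\zeta_t}n\Big)\,(\chi\,\Psi(h))'(\zeta_t)\Big].$$
The part where $j$ is irregular is negligible, by Lemma 4(a,b). The term containing $\chi'$ is then negligible, by (2.3). What remains is $\mathbf E[\chi\Psi'(h)\widetilde\Xi]$, whose integrand is bounded by $M\eta$. Hence
$$-\bar\Psi'(t)=\mathbf E[1_{\mathcal G_t}\Psi'(h)\,\widetilde\Xi]+O(M\eta J_*). \tag{5.17}$$

On $\mathcal G_t$ we have $|\Psi'(W)-\Psi'(h)|\le C(\nu+2\varepsilon)$, by (5.10). By (5.14), the expectations in (5.16) and (5.17) thus differ by $O(M\eta J_*)$. Therefore
$$D_1(t)=-e^{-\lambda}\bar\Psi'(t)+O(M\eta e^{-\lambda}J_*)+O(n^{-\infty}).$$
Together with (5.15), this proves Proposition 8. ∎

## 6. Proof of Theorem 1

Propositions 7 and 8 give
$$\mathcal D\le M\eta^{1/2}\big(e^{-\lambda}J+\mathcal N\big)+M\eta^{k/2}.$$
By (4.1) and Lemma 6, $-U'=D_1+N+O(n^{-\infty})$, with $N\ge0$. Integrate this over $[t_0,K]$ and over $[t_0,5K]$, and use (2.8). We obtain, respectively,
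$$U(t_0)\ge e^{-\lambda}+e^{-\lambda}J-\mathcal D-O(n^{-\infty}),\qquad U(t_0)\ge e^{-\lambda}+\mathcal N-\mathcal D-O(n^{-\infty}).$$
Adding the two inequalities gives
$$2\big(U(t_0)-e^{-\lambda}\big)\ge\big(1-M\eta^{1/2}\big)\big(e^{-\lambda}J+\mathcal N\big)-M\eta^{k/2}\ge-M\eta^{k/2},$$
because $M\eta^{1/2}<1$ for large $n$. The first inequality of (2.8) now gives (2.1). ∎

## 7. Consequences for quantization

### Proof of Theorem 2

Put $\alpha=p/n$. For periodic $X$, let $u_X(\lambda)$ be the uncovered proportion at ball density $\lambda$. This is the probability that $\varrho V_n\operatorname{dist}(x,X)^n>\lambda$. Therefore
$$Q_p(X)=V_n^{-\alpha}\int_0^\infty\alpha\lambda^{\alpha-1}u_X(\lambda)\,d\lambda,\qquad Z_{n,p}=V_n^{-\alpha}\int_0^\infty\alpha\lambda^{\alpha-1}e^{-\lambda}\,d\lambda. \tag{7.1}$$
Use Theorem 1 on $[0,K]$, and $u_X\ge0$ beyond $K$. Uniformly in $X$ and in $0<\alpha\le A$, this gives
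$$\int_0^\infty\alpha\lambda^{\alpha-1}\big(e^{-\lambda}-u_X(\lambda)\big)_+\,d\lambda=O(n^{-\infty}). \tag{7.2}$$

(a) By (7.1) and (7.2), $Q_p(X)\ge Z_{n,p}(1-O(n^{-\infty}))$. Given at most $N$ points, add all their $\mathbb Z^n$-translates. This does not increase distances, and it produces a periodic set of density at most $N$. So the same lower bound holds for $Q_{n,p}$. The upper bound is (1.1).

(b) The inequality $Q_{n,p}\le Q_{n,p}^{\rm lat}$ follows by restricting a fine lattice to a neighbourhood of the cube. For the other inequality it suffices, by (a), to find lattices that nearly attain $Z_{n,p}$. For $p=2$ this is done in [O].

We use Rogers's theorem [R], as stated in [ORW, §2]. Let $\Lambda$ be a Haar-random lattice of covolume one, and put $\eta_n=\frac n4\log\frac{27}{16}-3\log n$. Then
$$|\mathbb E\,u_\Lambda(\lambda)-e^{-\lambda}|\le Ce^{-\eta_n}\qquad(\lambda\le\eta_n).$$
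In particular, the event $\mathcal E=\{u_\Lambda(K)<1/2\}$ has probability $1-O(n^{-\infty})$.

A subset of the torus of measure greater than $1/2$, added to itself, is the whole torus. So on $\mathcal E$ the balls of twice the radius cover space, and $u_\Lambda(2^nK)=0$. The part of the integral in (7.1) beyond $K$ is then at most $2^pK^\alpha u_\Lambda(K)$. It follows that $\mathbb E[Q_p(\Lambda)\mid\mathcal E]\le Z_{n,p}(1+O(n^{-\infty}))$, as required.

(c) The hypothesis, together with (1.1), (7.1) and (7.2), gives $\int_0^\infty\lambda^{\alpha-1}|u_{X_n}(\lambda)-e^{-\lambda}|\,d\lambda\to0$. The functions $u_{X_n}$ are monotone, so $u_{X_n}(\lambda)\to e^{-\lambda}$ for every $\lambda>0$. ∎

### Proof of Corollary 3

Let $\Sigma$ be the regular simplex whose vertices are the standard basis vectors $e_0,\dots,e_n$ of $\mathbb R^{n+1}$. Let $\Omega$ be its solid angle at a vertex, as a fraction of the full angle. A face-to-face tiling by copies of $\Sigma$ would have $\varrho_\Sigma=(n+1)\Omega/\operatorname{vol}\Sigma$ vertices per unit volume.

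The Conway–Sloane bound [CS] is
$$G_n^{\rm CS}=\frac1n\cdot\frac{n+3-2H_{n+2}}{n+1}\cdot\varrho_\Sigma^{2/n},\qquad H_l=\sum_{i\le l}\frac1i .$$
The middle factor is the mean squared distance from a point of $\Sigma$ to the nearest vertex. In [CS], $\Omega$ is written using Schläfli's function.

Let $b$ be uniform on the facet opposite $e_0$. Computing the volume of the unit sector at $e_0$ in cone coordinates gives
$$\varrho_\Sigma V_n=(n+1)\,\mathbb E|b-e_0|^{-n}=(n+1)\,\mathbb E(1+|b|^2)^{-n/2}.$$
The Dirichlet moment formulas give
$$\mathbb E|b|^2=\frac2{n+1},\qquad\operatorname{Var}|b|^2=\frac{4(n-1)}{(n+1)^2(n+2)(n+3)}.$$
The function $a\mapsto(1+a)^{-n/2}$ has second derivative $O(n^2)$ on $[0,\infty)$. Taylor expansion about the mean therefore gives $\varrho_\Sigma V_n=(n/e)(1+O(1/n))$.

Since $H_{n+2}=\log n+\gamma+O(1/n)$,
$$\begin{aligned}\log\big(nV_n^{2/n}G_n^{\rm CS}\big)&=\log\Big(1-\frac{2(H_{n+2}-1)}{n+1}\Big)+\frac{2(\log n-1)}n+O(n^{-2})\\&=-\frac{2\gamma}n-\frac{2\log^2n}{n^2}+O\Big(\frac{\log n}{n^2}\Big).\end{aligned}$$
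By Theorem 2(a),
$$\log\big(nV_n^{2/n}G_n\big)=\log\Gamma(1+2/n)+O(n^{-\infty})=-\frac{2\gamma}n+O(n^{-2}).$$
Subtracting the two expansions proves the corollary. ∎
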